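\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\calR}{\mathcal R}
\newcommand{\hg}{\widehat\gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\title{Long-time existence and the continuum limit\\ for the network flow of honeycombs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the macroscopic law of motion of a planar network with many six-sided grains moving by curvature. As the grain size tends to zero, the network flow converges to a flow of diffeomorphisms. If the grains have equal areas, this is the Lagrangian mean curvature flow of a graph in $\RR^4$. From this we obtain a long-time existence theorem whose hypotheses concern one grain at a time and do not depend on the number of grains. If every grain of a periodic honeycomb has area one, nearly straight sides, and perimeter a definite amount below that of the $60^\circ$ rhombus of area one, then the flow never becomes singular. The rhombus is the sharp threshold. Beyond it, the Lagrangian flow predicts the first singular time of the network flow.
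\end{abstract}

\section{Introduction}

The subject of this paper is the flow by curvature of planar networks with a very large number of curves. We show that, in the absence of topological defects, such a network is governed on large scales by a single partial differential equation, and we use this equation to decide whether the flow becomes singular.

A network is \emph{regular} if its curves meet in threes at angles $2\pi/3$. It moves by curvature if it stays regular and each curve has normal velocity
\begin{equation}\label{flow}
\langle\del_t\gamma,\nu\rangle=k .
\end{equation}
This is Mullins' model \cite{Mu} for the grain boundaries in a metal. Weak solutions were constructed by Brakke \cite{Br} and by Kim and Tonegawa \cite{KT}. The classical theory begins with Bronsard and Reitich \cite{BrRe}, Kinderlehrer and Liu \cite{KL}, and Mantegazza, Novaga and Tortorelli \cite{MNT}; see the survey \cite{MNPS}. Ilmanen, Neves and Schulze \cite{INS}, and then Lira, Mazzeo, Pluda and S\'aez \cite{LMPS}, showed how to start the flow from an irregular network, and hence how to restart it after a singularity with bounded curvature.

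The classical existence theorems work on the time scale of a single grain: if the edges have length about $\eps$, they describe times of order at most $\eps^2$. Long-time existence is known for special networks with few junctions, and near a given stationary network \cite{KL,PP}, in a neighborhood which depends on that network. A piece of metal, however, contains a great many grains, and its behavior for $t\gg\eps^2$ is known mainly through simulations and conjectures, cf.\ \cite{Sch}.

Only one class of networks can have a classical flow on this longer time scale. Consider a network on a flat torus whose complementary regions, the \emph{grains}, are discs of area $O(\eps^2)$. By the von Neumann--Mullins law, the area of an $n$-sided grain changes at the rate $(n-6)\pi/3$. By Euler's formula, the average of $n$ is $6$. So the flow becomes singular by time $O(\eps^2)$ unless every grain has six sides. We call these networks \emph{honeycombs}, and ask how they move and for how long.

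Label the grains of a honeycomb by the points of a triangular lattice of mesh $\eps$. From far away, the network is described by a diffeomorphism $z=u(\xi)$ of $\RR^2=\CC$, which sends a label to the position of its grain. Let $\Theta(z)$ be the rotation angle in the polar decomposition of $Du$ at $u^{-1}(z)$. The macroscopic law turns out to be
\begin{equation}\label{limit}
\del_t u=(i\nabla\Theta)\circ u,\qquad \Theta\circ u=\arg\frac{\del u}{\del\xi}.
\end{equation}
Thus the grains are carried by an incompressible flow whose stream function is their own orientation. If $u$ preserves area, then \eqref{limit} says exactly that the graph of $u$, a Lagrangian surface in $\RR^4$, moves by mean curvature.

In the following statements all networks are periodic. Convergence \emph{in the mean} refers to the labels in $L^1$ and the orientations in $L^2$. \emph{Strong} convergence is uniform convergence of positions, orientations and rescaled edge lengths. See Definition~\ref{conv}.

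\begin{theorem}\label{thmA}
Let $u$ be a smooth solution of \eqref{limit} and let $\Gamma^\eps(t)$ be honeycombs of mesh $\eps$ moving by curvature, for $0\le t\le T$. Assume one of the following:
\begin{itemize}
\item[a)] $u$ preserves area, and the grains have areas $(1+o(1))\eps^2$, uniformly;
\item[b)] for some $M$, the grains have areas at least $\eps^2/M$ and their perimeters stay below $M\eps$.
\end{itemize}
If $\Gamma^\eps(0)\to u(0)$ in the mean, then $\Gamma^\eps(t)\to u(t)$ in the mean, uniformly for $t\le T$.
\end{theorem}

In case a) nothing is assumed about the shapes of the grains. In case b) the areas may vary wildly from grain to grain, and the limit equation is still the same.

Our main result says that the classical flow really does survive. Let
\[
L_*=4\,(4/3)^{1/4}=4.298\ldots
\]
be the perimeter of the $60^\circ$ rhombus of area one. The regular hexagon of area one has perimeter $3.722\ldots$.

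\begin{theorem}\label{thmB}
Given $L_0<L_1<L_*$, there are $\delta,c,C>0$ with the following property. Let $\Gamma_0$ be any honeycomb, on any flat torus, each of whose grains $G$ satisfies
\[
|G|=1,\qquad \operatorname{length}(\del G)\le L_0,\qquad \int_{\del G}|k|\,ds\le\delta .
\]
Then its flow is a honeycomb for all $t\ge0$, with edges longer than $c$ and perimeters less than $L_1$, and it converges to a stationary honeycomb. There is an area-preserving solution $u$ of \eqref{limit} such that the grain with label $p$ stays within distance $C$ of $u(p,t)$ for all time.

If $L_0>L_*$, then for every $\delta>0$ some honeycomb satisfying these three conditions becomes singular in finite time.
\end{theorem}

The network $\Gamma_0$ need not be near any stationary one. For example, it may approximate a twist map $re^{i\phi}\mapsto re^{i(\phi+f(r))}$ with $|rf'|\le1$, and such a map can wind the grains around the origin any number of times.

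The singularities in the last assertion are found by following the limit flow. Each matrix $F$ with $\det F>0$ determines three numbers $\ell_0(F),\ell_1(F),\ell_2(F)$, given in \eqref{ell}. When they are positive, they are the edge lengths of the stationary honeycomb with deformation $F$. For a solution of \eqref{limit}, let $\ell(t)=\min_{j,\xi}\ell_j(Du(\xi,t))$ and
\[
T_-=\inf\{t:\ell(t)\le0\},\qquad T_+=\inf\{t:\ell(t)<0\}.
\]

\begin{theorem}\label{thmC}
Let $u$ be an area-preserving solution of \eqref{limit} on $[0,\infty)$ with $\ell(0)>0$. There exist honeycombs $\Gamma^\eps_0$ with grains of area $\eps^2$ which converge strongly to $u(0)$. For every such family, the first singular times $T_\eps$ satisfy
\[
T_-\le\liminf_{\eps\to0}T_\eps\le\limsup_{\eps\to0}T_\eps\le T_+,
\]
and $\Gamma^\eps(t)\to u(t)$ strongly, uniformly on compact subsets of $[0,T_-)$.
\end{theorem}

An analogy between the two flows was already exploited in \cite{INS}, where the angle function and the primitive of the Liouville form were carried over from Neves' work on Lagrangian flows. To our knowledge, it has not been observed that one flow is a limit of the other. The homogeneously deformed honeycombs go back to Princen's work on foams \cite{Pr}. On the Lagrangian side we use the long-time existence theorem and maximum principle of Wang \cite{Wa}, see also Smoczyk \cite{Sm}. For networks, this principle says that the largest perimeter of a grain essentially cannot increase.

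Theorem~\ref{thmA} follows from a relative entropy inequality in the spirit of Fischer, Hensel, Laux and Simon \cite{FHLS}. The comparison object is now a solution of \eqref{limit} instead of a network, which makes the constants independent of $\eps$. The proof of Theorem~\ref{thmB} has the same outline as that of the main theorem in \cite{LMPS}: first an accurate approximate solution, then a stability estimate. Our expansion is a two-scale one \cite{BLP}, and its error is integrable over all time. Stability comes from a maximum principle for the area between the true and approximate networks, so nothing is lost as time or the number of grains grows.

In \S2 we describe the two flows, and \S3 contains the proof of Theorem~\ref{thmA}. Approximate solutions are built in \S4 and shown to be stable in \S5. Long-time existence is proved in \S6. Theorem~\ref{thmC} and the sharpness of $L_*$ are in \S7, and \S8 discusses what remains open.

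\section{The evolution equations}

We write $z\times w=\operatorname{Im}(\bar zw)$ and $\omega_j=e^{2\pi ij/3}$. We denote the area form by $\Omega$, the rotation by $\theta$ by $R_\theta$, and set $J=R_{\pi/2}$.

\subsection{Honeycombs}

Let $H$ be the network of regular hexagons of area one, with side $\ell_*=(2/(3\sqrt3))^{1/2}$. We place it so that the centers form a lattice $\Lambda$ and the vertices are $\pm\ell_*+\Lambda$. Orient each edge from $\ell_*+\Lambda$ to $-\ell_*+\Lambda$. Its direction is then one of the $\omega_j$, and we say that it has type $j$. Arclength on $H$ is denoted by $x$.

Given a lattice $\Lambda'$ and a linear map $\Pi$, a map $f$ is \emph{equivariant} if $f(\xi+p)=f(\xi)+\Pi p$ for $p\in\Lambda'$. We write $\TT=\CC/\Pi\Lambda'$. Maps which are compared always have the same $\Lambda'$ and $\Pi$. Solutions of \eqref{limit} are always equivariant orientation-preserving diffeomorphisms.

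\begin{definition}
Let $\Lambda'\subset\eps\Lambda$. A \emph{honeycomb of mesh $\eps$} is the restriction $\gamma$ to $\eps H$ of an equivariant orientation-preserving homeomorphism of $\CC$, such that the edges are smooth regular curves meeting at angles $2\pi/3$. We write $\Gamma$ for its image in $\TT$, and $G_p$ for the grain corresponding to the cell centered at $p\in\eps\Lambda$.
\end{definition}

The mesh only normalizes the labels; in Theorem~\ref{thmB} it is $1$. No compatibility conditions of higher order are imposed at the vertices.

On an edge of type $j$, write the unit tangent as $\tau=e^{i\theta}\omega_j$, and set $\nu=i\tau$, so that $k=\theta_s$. The angle condition says that $e^{i\theta}$ is continuous on $\Gamma$. A simple cycle in $\Gamma$ has the same total turning and the same corner angles as the corresponding cycle in $\eps H/\Lambda'$. Hence $\oint k\,ds=0$ along it, and $\theta$ is a continuous real function on $\Gamma$. Likewise $\Theta$ is a real function on $\TT$, because $u$ maps simple closed geodesics to curves of total turning zero.

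\subsection{The network flow}

A honeycomb has a unique flow \eqref{flow}, smooth for $t>0$ and continuous in $C^1$ at $t=0$. It can be continued as long as the curvature is bounded and no edge length tends to zero \cite{MNPS,GMP}. The \emph{first singular time} is the end of the maximal interval on which the flow is a honeycomb. The areas of the grains are constant.

Let $\del_t$ denote the normal time derivative. Say that a function $f$ on $\Gamma$ satisfies the \emph{Kirchhoff condition} if it is continuous and the three values of $f_s$ at each vertex add up to zero. The angle satisfies this condition, as does the restriction of any smooth function $f(z,t)$, and
\begin{equation}\label{heat}
(\del_t-\del_s^2)\theta=0,\qquad(\del_t-\del_s^2)(f|_\Gamma)=f_t-D^2f(\tau,\tau),
\end{equation}
cf.\ \cite[\S3]{INS}. For such functions, integration by parts and the formula $\frac d{dt}\int f\,ds=\int(\del_tf-k^2f)\,ds$ hold without vertex terms. The maximum principle also holds, since all three derivatives vanish at a vertex where $f$ is maximal.

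We use the local regularity theorem \cite[Theorem 1.3]{INS} in the following form. If all Gaussian density ratios of a regular flow at scales below $r_0$ are at most $1.51$, which is less than $\sqrt{2\pi/e}$, then
\begin{equation}\label{reg}
|k|\le C(r_0)\max\{1,t^{-1/2}\}.
\end{equation}

\subsection{Affine honeycombs}

Write a matrix with positive determinant as $F\xi=a\xi+b\bar\xi$, with $|a|>|b|$. Then $\Theta=\arg a$ is its rotation angle. Set
\begin{equation}\label{ell}
\ell_j(F)=\ell_*|a|\Big(1+2\operatorname{Re}\frac{b\,\omega_j}{a}\Big),\qquad\tau_j=e^{i\Theta}\omega_j,\qquad\nu_j=i\tau_j .
\end{equation}
Since $\ell_j\tau_j=\ell_*(F\omega_j+\bar be^{2i\Theta})$, these are the unique real numbers with
\begin{equation}\label{close}
\ell_j\tau_j-\ell_l\tau_l=\ell_*F(\omega_j-\omega_l)\quad\text{for all }j,l.
\end{equation}
Call $F$ \emph{admissible} if all $\ell_j(F)$ are positive. In that case there is a unique odd map $\gamma_F:H\to\CC$ which is affine on the edges and has edge vectors $\ell_j\tau_j$. It is a stationary honeycomb, and $\gamma_F(\xi+p)=\gamma_F(\xi)+Fp$ for all $p\in\Lambda$.

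The perimeter of its grains is $2\sum\ell_j=6\ell_*|a|$. If $\det F=|a|^2-|b|^2=1$, then
\begin{equation}\label{threshold}
6\ell_*|a|<L_*\iff|a|<2/\sqrt3\iff|b/a|<1/2\ \Longrightarrow\ F\text{ is admissible}.
\end{equation}

The matrix $N=R_\Theta F^{-1}$ is symmetric and positive definite. Using $\sum\ell_j\omega_j^2=3\ell_*|a|b/a$, one finds
\begin{equation}\label{Nsum}
N=\sqrt3\,\ell_*\sum_j\ell_j(F)\,\nu_j\otimes\nu_j\qquad\text{if }\det F=1 .
\end{equation}

\subsection{The limit flow}

Let $u$ solve \eqref{limit}, and put $v=u^{-1}$ and $B=J\nabla\Theta$. Then $v_t+B\cdot\nabla v=0$, and $Dv=R_{-\Theta}N$ with $N$ as above. Differentiating, and using $B\cdot\nabla\Theta=0$, we get
\[
-\Theta_tJN+(\del_t+B\cdot\nabla)N=-NJD^2\Theta .
\]
Multiply by $J$ and take the trace. This gives
\begin{equation}\label{Theta}
\Theta_t=\mathfrak a:D^2\Theta,\qquad\mathfrak a=\frac{\cof N}{\tr N}=\frac{N^{-1}}{\tr N^{-1}} .
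\end{equation}

Suppose now that $\det Du=1$. Then $\Sigma_t=\{(\bar\xi,u(\xi,t))\}$ is Lagrangian in $\CC^2$. Since $d\bar\xi\wedge du=2ia\,\Omega$ with $a=\del u/\del\xi$, its area element is $2|a|$ and its Lagrangian angle is $\Theta+\pi/2$. Its mean curvature vector $\vec H=i\nabla^\Sigma\Theta$ is therefore the normal part of $(0,i\nabla\Theta)$. A vertical vector is determined by its normal part. So \eqref{limit} is the mean curvature flow of $\Sigma_t$, that is,
\begin{equation}\label{mcf}
u_t=g^{ij}\del_i\del_ju,\qquad g=I+Du^TDu .
\end{equation}

Wang \cite{Wa} proved that this flow, started from any equivariant area-preserving diffeomorphism, exists for all time and consists of such diffeomorphisms. He also showed that $1/|a|\in(0,1]$ satisfies
\begin{equation}\label{wang}
(\del_t-\Delta_\Sigma)\frac1{|a|}=\frac{2|A|^2-|\vec H|^2}{|a|}\ge\frac{2|A|^2}{3|a|},
\end{equation}
where $A$ is the second fundamental form. In particular $\max|a|$ is nonincreasing, which bounds $Du$. We need estimates which do not depend on the torus.

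\begin{proposition}\label{decay}
Let $u$ be an area-preserving solution with $|Du(0)|\le M$. Then $|D^nu|\le C(M,n)\,t^{(1-n)/2}$ for $n\ge1$. If moreover $|D^nu(0)|\le MR^{1-n}$ for $n\le n_0$, then
\begin{equation}\label{lam}
|D^nu|\le C(M,n_0)\,\lambda^{n-1}\quad\text{for }1\le n\le n_0,\qquad\lambda=(R^2+t)^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We first show that $t|A|^2\le C(M)$, by a variant of the blowup argument in \cite{Wa}. If this fails, rescale at points where $t|A|^2$ is large and maximal up to that time. In the limit we get a flow of entire graphs on $(-\infty,0]$, with bounded gradient and curvature, and with $|A|=1$ at the origin at time $0$.

Let $\varrho$ be the backward heat kernel centered there. Huisken's formula \cite{Hu} and \eqref{wang} give
\[
\frac d{dt}\int\Big(1-\frac1{|a|}\Big)\varrho\le-c\int|A|^2\varrho .
\]
The integral on the left is bounded. Hence $|t_l|\int_{\Sigma_{t_l}}|A|^2\varrho\to0$ for some $t_l\to-\infty$. The surfaces $|t_l|^{-1/2}\Sigma_{t_l}$ have Gaussian area at least $1$, so they meet a fixed ball. They are graphs of uniformly Lipschitz maps whose second derivatives tend to $0$ in $L^2_{\rm loc}$. A subsequence converges in $W^{1,2}_{\rm loc}$ to an affine map, so the Gaussian areas tend to $1$. By monotonicity the flow is self-similarly shrinking. Its curvature is bounded, so it is flat, a contradiction.

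The standard interior estimates now bound the higher derivatives. For \eqref{lam}, scale so that $R=1$. The function $f=\sum_{n\le n_0-2}|\nabla^nA|^2$ satisfies $(\del_t-\Delta)f\le Cf^2$, so it stays bounded for a definite time. After that time the first estimate applies.
\end{proof}

\begin{corollary}\label{C1}
Let $u^l,u$ be area-preserving solutions with $u^l(0)\to u(0)$ in $C^1$. Then $u^l(t)\to u(t)$ in $C^1$, uniformly on bounded time intervals.
\end{corollary}

\begin{proof}
Let $Y=u^l-u$ and $\sigma=\|Y(0)\|_{C^1}\le1$. By \eqref{mcf},
\[
|Y_t-g^{ij}(Du^l)\del_i\del_jY|\le C|DY|\le C,
\]
with uniformly elliptic coefficients. The maximum principle for $|Y|^2$ gives $|Y|\le C\sigma$. The barriers $\sigma(r+(|\xi-\xi_0|^2+4t)/r)+Ct$ show that $Y(t)$ oscillates by at most $C(\sigma\sqrt t+t)$ on balls of radius $\sqrt t$. Since $|D^2Y|\le C/\sqrt t$, interpolation gives $|DY|^2\le C\min\{\sigma/\sqrt t,\ \sigma+\sqrt t\}\le C\sqrt\sigma$.
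\end{proof}

\section{The continuum limit}

For a honeycomb of mesh $\eps$, define the \emph{label map} $V$ by $V=p$ on $G_p$, and let $dm=\sqrt3\,\ell_*\eps\,ds$. When an edge of type $j$ is crossed in the direction $\nu$, the label jumps by $i\sqrt3\,\ell_*\eps\,\omega_j$. Therefore
\begin{equation}\label{DV}
DV=R_{-\theta}\,\nu\otimes\nu\,dm,\qquad\text{while}\qquad Dv=R_{-\Theta}N\,dz .
\end{equation}

\begin{definition}\label{conv}
Honeycombs $\Gamma^\eps$ converge to $u$ \emph{in the mean} if $V-v\to0$ in $L^1(\TT)$ and $\int_{\Gamma^\eps}(\theta-\Theta)^2dm\to0$. They converge \emph{strongly} if $\gamma-u$ and $\theta-\Theta$ tend to zero uniformly, and so does $\eps^{-1}\operatorname{length}\gamma(e)-\ell_j(Du|_e)$ over all edges $e$, where $j$ is the type of $e$.
\end{definition}

Fix a solution $u$ on $[0,T]$, and a flow of honeycombs on a subinterval starting at $0$. Constants in this section may depend on $u$, $T$ and $M$, but not otherwise on the honeycombs. Put
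\[
\zeta=\theta-\Theta,\qquad E=\frac12\int_\Gamma\zeta^2\,dm,\qquad D=\int_\Gamma\zeta_s^2\,dm .
\]
Let $Q_0=\Theta_tI-\cof D^2\Theta$. Then $Q_0:N=0$ by \eqref{Theta}, and $(\del_t-\del_s^2)\zeta=-Q_0(\nu,\nu)$ by \eqref{heat}. Hence
\begin{equation}\label{entropy}
E'+D\le-\int_\Gamma\zeta\,Q_0(\nu,\nu)\,dm .
\end{equation}
The field $B$ is divergence free and transports $v$. The normal velocity of $\Gamma$ relative to $B$ is $k-B\cdot\nu=\zeta_s$. So for locally Lipschitz $f$,
\begin{equation}\label{labels}
\frac d{dt}\int_\TT f(V-v)\,dz=\int_\Gamma\zeta_s\,\big[f(V_--v)-f(V_+-v)\big]\,ds,
\end{equation}
where $V_\pm$ are the labels on the sides $\pm\nu$.

It remains to estimate the right side of \eqref{entropy}, which would vanish if $\nu\otimes\nu\,dm$ were replaced by $N\,dz$. For each grain choose $z_p\in\del G_p$ where $|\zeta|$ is smallest, and write $\zeta_p=\zeta(z_p)$. In both cases of Theorem~\ref{thmA} the isoperimetric inequality gives $m(\del G_p)\ge c\eps^2$, so $\sum\eps^2\zeta_p^2\le CE$.

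\subsection{Grains of nearly equal area}

Assume that $\det Du=1$ and $\big||G_p|-\eps^2\big|\le\beta\eps^2$, with $\beta\le1/2$. Define
\[
N_p=\frac1{2\eps^2}\int_{\del G_p}\nu\otimes\nu\,dm,\qquad\kappa_p=\int_{\del G_p}|k|\,ds .
\]
We measure how far the grains are from their predicted shapes by
\[
W=\sum_p\eps^2W_p,\qquad W_p=\min\big\{|N_p-N(z_p)|,\ |N_p-N(z_p)|^2\big\}.
\]

\begin{lemma}\label{hexagon}
If $G_p$ has perimeter $L$, then $|G_p|\le\eps^2\det N_p+CL^2\kappa_p$.
\end{lemma}

\begin{proof}
Let the sides have lengths $s_0,\dots,s_5$. On the $n$-th side, the counterclockwise unit tangent $\mathsf t$ is within $\kappa_p$ of $e^{i(\theta_0+n\pi/3)}$, for some $\theta_0$. Both $|G_p|=\frac12\iint_{s<s'}\mathsf t(s)\times\mathsf t(s')$ and $\eps^2\det N_p$ change by $O(L^2\kappa_p)$ if $\mathsf t$ is replaced by these constants. The same is true if we then change the $s_n$ by $O(L\min\{\kappa_p,1\})$ so that the resulting polygon closes up.

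Closing up means that $s_0-s_3=s_4-s_1=s_2-s_5=:2d$. With $l_n=(s_n+s_{n+3})/2$, the two quantities then equal
\[
\tfrac{\sqrt3}2(l_0l_1+l_1l_2+l_2l_0-d^2)\qquad\text{and}\qquad\tfrac{\sqrt3}2(l_0l_1+l_1l_2+l_2l_0).\qedhere
\]
\end{proof}

\begin{proposition}\label{equal}
For small $\eps$, with $\sigma=E(0)+\eps+\beta$,
\[
E(t)+\int_0^t(D+W)\le C\sigma,\qquad\|V-v\|_{L^1}(t)\le\|V-v\|_{L^1}(0)+C(\sqrt\sigma+\sigma).
\]
\end{proposition}

\begin{proof}
Call a grain \emph{long} if $\tr N_p>M_0$, and \emph{short} otherwise. Here $M_0$ is a large constant, so that for long grains $\eps^2W_p$ is comparable to $m(\del G_p)$. Short grains have perimeter at most $C\eps$. There are $|\TT|/\eps^2$ grains, so $m(\Gamma)\le C(1+W)$. With $\calR=\eps(1+D+W)$, it follows that
\begin{equation}\label{kap}
\sum\eps^2\kappa_p\le C\eps\int(1+|\zeta_s|)\,dm\le C\calR .
\end{equation}

\emph{Step 1.} We claim that for every smooth symmetric $Q$ with $Q:N=0$, and every $\eta>0$,
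\begin{equation}\label{step1}
\Big|\int\zeta\,Q(\nu,\nu)\,dm\Big|\le\eta W+C_\eta E+C\calR .
\end{equation}
The integral is half the sum of the integrals over the $\del G_p$. On long grains use Young's inequality for $|\zeta|\cdot1$. On short grains replace $\zeta$ and $Q$ by their values at $z_p$, at a total cost $C\eps\int(|\zeta_s|+|\zeta|)\,dm\le C(\calR+E)$. What remains is $\sum\eps^2\zeta_p\,Q(z_p):(N_p-N(z_p))$, and Young's inequality applies again.

\emph{Step 2.} Let $X=\int N^{-1}(\nu,\nu)\,dm-2|\TT|$. We claim that
\begin{equation}\label{step2}
X\ge cW-C(\calR+\beta).
\end{equation}
Each grain contributes $\frac12\int_{\del G_p}N^{-1}(\nu,\nu)\,dm-2\eps^2$ to $X$. For a long grain this is at least $c\eps^2W_p$. For a short grain it is at least $\eps^2(\mu_1+\mu_2-2-C\eps)$, where $\mu_1,\mu_2\in[0,C]$ are the eigenvalues of $N(z_p)^{-1}N_p$.

By Lemma~\ref{hexagon}, $\mu_1\mu_2\ge1-\beta_p$ with $\beta_p=\beta+C\kappa_p$. If $\beta_p\le1/2$, the inequality $\mu-1-\log\mu\ge c(\mu-1)^2$ on $(0,C]$ gives
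\[
\mu_1+\mu_2-2\ge cW_p-C\beta_p .
\]
If $\beta_p>1/2$ this holds trivially. Summing and using \eqref{kap} proves \eqref{step2}.

\emph{Step 3.} The matrix $\cof Dv=R_{-\Theta}N^{-1}$ is divergence free, and $V-v$ is periodic. So $\int\cof Dv:DV=\int\cof Dv:Dv=2|\TT|$. By \eqref{DV}, this reads
\[
\int\big[\cos\zeta\;N^{-1}(\nu,\nu)+\sin\zeta\;Q_1(\nu,\nu)\big]\,dm=2|\TT|,
\]
where $Q_1$ is the symmetric part of $JN^{-1}$. Thus $X=-\int\zeta\,Q_1(\nu,\nu)\,dm+O(E)$. Since $Q_1:N=\tr J=0$, Steps 1 and 2 give $W\le C(E+\calR+\beta)$. For small $\eps$ we conclude that
\[
W\le C(E+\eps D+\eps+\beta).
\]

Now \eqref{entropy} and \eqref{step1} yield $E'+D/2\le C(E+\eps+\beta)$, and Gronwall's lemma proves the first estimate. The second follows from \eqref{labels} with $f=|\cdot|$, whose right side is at most $\int|\zeta_s|\,dm\le(Dm(\Gamma))^{1/2}$.
\end{proof}

This proves case a) of Theorem~\ref{thmA}. Since no geometric bounds were assumed, it also gives a criterion for singularities.

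\begin{corollary}\label{sing}
Let $u$ be an area-preserving solution with $\ell(t_1)<0$ for some $t_1>0$. If $\Gamma_0^\eps$ are honeycombs with $E(0)+\beta\to0$, then $T_\eps\le t_1$ for small $\eps$.
\end{corollary}

\begin{proof}
The three matrices $\nu_j\otimes\nu_j$ are linearly independent. Let $\mathcal C(z,t)$ be the closed convex cone they span. By \eqref{Nsum}, $N$ has distance at least $c$ from $\mathcal C$ on a set $U\times[t_1-c,t_1]$, where $U$ is a disc. On the other hand, for a short grain $N_p$ is within $C(\kappa_p+|\zeta_p|)$ of $\mathcal C(z_p,t)$.

Suppose that $T_\eps>t_1$. During this time interval, every grain which meets the concentric disc of half the radius has $W_p+\kappa_p+\zeta_p^2\ge c$. There are at least $c/\eps^2$ such grains, so $W+E+\calR\ge c$. For small $\eps$ this contradicts Proposition~\ref{equal}.
\end{proof}

\subsection{Grains of arbitrary area}

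We turn to case b). Every ball of radius $\eps$ now meets a bounded number of grains. In particular $V-v$ has bounded oscillation, and we may replace its $L^1$ norm by $Y=\int|V-v|^2dz$.

Let $\widetilde\zeta$ be the mollification at scale $\eps$ of $\sum\zeta_p1_{G_p}$. Two grains within distance $\eps$ of each other are joined by a chain of boundedly many adjacent grains. The difference of their values $\zeta_p$ is at most $\int|\zeta_s|\,ds$ over the boundaries in this chain. By the Cauchy--Schwarz inequality,
\[
\int\widetilde\zeta^{\,2}dz\le CE,\qquad\int|\nabla\widetilde\zeta|^2dz\le CD,\qquad\int|\zeta-\widetilde\zeta|\,dm\le C\eps\sqrt D .
\]
Let $K=R_{-\Theta}Q_0$. Then $K:Dv=0$, and $K:DV=(Q_0(\nu,\nu)+O(|\zeta|))\,dm$. So, up to an error $C(E+\eps\sqrt D)$, the right side of \eqref{entropy} equals
\[
-\int\widetilde\zeta\,K:D(V-v)=\int(V-v)\cdot\operatorname{div}(\widetilde\zeta K)\,dz\le C\sqrt Y\,(\sqrt E+\sqrt D).
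\]
Also $\int|V_\pm-v|^2dm\le C(Y+\eps^2)$, so \eqref{labels} gives $Y'\le C\sqrt D\,(\sqrt Y+\eps)$. Altogether,
\[
(E+Y)'\le C(E+Y+\eps^2).
\]
This completes the proof of Theorem~\ref{thmA}.\qed

\section{Approximate solutions}

In \S\S4--6 the mesh is $1$, and no constant depends on the torus.

\subsection{The area between two networks}

For maps $f,g$ into $\CC$, define the $1$-form
\[
\alpha(f,g)=\tfrac12\,d(f+g)\times(g-f)=\tfrac12(f\times df-g\times dg)+\tfrac12\,d(f\times g).
\]
The second expression shows that
\begin{equation}\label{alpha}
\begin{gathered}
d\alpha(f,g)=f^*\Omega-g^*\Omega,\\
\alpha(f_1,f_2)+\alpha(f_2,f_3)=\alpha(f_1,f_3)+\tfrac12\,d\big[(f_2-f_1)\times(f_3-f_2)\big].
\end{gathered}
\end{equation}
If $f,g$ are defined on $H$ and $\alpha(f,g)$ is exact, then corresponding cells enclose equal areas.

A \emph{Hamiltonian} for a family $f(t):H\to\CC$ is a continuous function $h$ with $h_x=f_x\times f_t$. A family of honeycombs moves by curvature exactly when $\theta$ is a Hamiltonian. The restriction to $H$ of a solution of \eqref{limit} has Hamiltonian $\Theta\circ u$, which we abbreviate to $\Theta$. If $f$ has Hamiltonian $h$ and $\alpha(f,g)(\del_x)=\psi_x$, then by \eqref{alpha} the function $h+\psi_t-\alpha(f,g)(\del_t)$ is a Hamiltonian for $g$.

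We therefore look for a network $u+w$ and a function $\psi$, with $w$ and $\psi$ continuous on $H$, such that
\begin{align}
\psi_x&=(u_x+\tfrac12w_x)\times w,\label{C}\\
\arg\big((u_x+w_x)/\omega_j\big)&=\Theta+\psi_t-(u_t+\tfrac12w_t)\times w\label{E}
\end{align}
on the edges of type $j$. The angle condition is contained in \eqref{E}, because its right side is continuous at the vertices.

For admissible $F$, the function $w_0(F,y)=\gamma_F(y)-Fy$ is odd and $\Lambda$-periodic. It is affine on each edge, and so vanishes at the midpoints, which are the fixed points of $y\mapsto-y$ on the graph $H/\Lambda$. This involution preserves $\alpha(Fy,\gamma_F)$ and acts by $-1$ on the homology of the graph. Hence $\alpha(Fy,\gamma_F)=d\psi_0(F,y)$ for a unique function $\psi_0$ on $H/\Lambda$ of mean zero. Both $w_0$ and $\psi_0$ are smooth in $F$.

\subsection{The expansion}

Fix a large integer $n_0$; only a bounded number of derivatives of $u$ will be used.

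\begin{proposition}\label{approx}
Let $\calK$ be a compact set of admissible matrices. Let $u$ be an area-preserving solution on $[0,T)$, $T\le\infty$, which satisfies $Du\in\calK$ and \eqref{lam}. If $R$ is large, there is a family of equivariant maps $\hg(t):H\to\CC$, smooth on the edges, with the following properties.
\begin{itemize}
\item[i)] On the edges of type $j$,
\[
\hg=u+w_0(Du,\xi)+O(1/R),\qquad\hg_x=\ell_*^{-1}\ell_j(Du)\,\tau_j+O(1/R),\qquad\hg_{xx}=O(1/R).
\]
\item[ii)] At $t=0$, $\alpha(u,\hg)$ has a periodic primitive equal to $\psi_0(Du,\xi)+O(1/R)$.
\item[iii)] The family has a periodic Hamiltonian $\widehat h$, and its angle $\widehat\theta=\arg(\hg_x/\omega_j)$ satisfies
\[
\int_0^T\sup_H|\widehat h-\widehat\theta|\,dt\le C/R .
\]
\end{itemize}
All constants depend only on $\calK$ and on the constant in \eqref{lam}.
\end{proposition}

The terms of the expansion come from a linear problem on $H/\Lambda$, which has two vertices and three edges. Write $X_0=\del_y\gamma_F$ and $ds=|X_0|\,dy$.

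\begin{lemma}\label{cell}
Let $F$ be admissible, and let $P,Q$ be smooth on each edge of $H/\Lambda$, with $\int Q\,ds=0$. Then there are continuous $w,\psi$ with
\[
\psi_y-(F\omega_j+\tfrac12\del_yw_0)\times w-\tfrac12w_y\times w_0=P,\qquad\operatorname{Im}(w_y/X_0)=Q .
\]
They can be chosen linear in $(P,Q)$ and smooth in $F$.
\end{lemma}

\begin{proof}
Put $f=w\cdot\nu_j$ and $\widetilde\psi=\psi-\frac12w\times w_0$. The equations become $\widetilde\psi_s=f+P/|X_0|$ and $f_s=Q$. The second determines $f$ up to its three values $f_j$ at the initial vertex.

The function $f$ is the normal component of a continuous $w$ exactly when its three values add up to zero at each vertex. Since $\int Q\,ds=0$, this is the single condition $\sum f_j=0$. A continuous $\widetilde\psi$ exists exactly when the integral of $f+P/|X_0|$ is the same over all three edges. This integral is $\ell_jf_j$ plus a known quantity. As $\ell_j>0$, these conditions determine the $f_j$ uniquely. Take the tangential component of $w$ affine on each edge, and $\psi$ of mean zero.
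\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
We take
\[
w=w_0+w_1+w_2,\qquad\psi=\varphi+\psi_0+\psi_1+\psi_2 .
\]
Each term is a function of $(\xi,t)$ and of $y\in H/\Lambda$, evaluated at $y=\xi$. Here $F=Du(\xi,t)$, and $\varphi$ does not depend on $y$. On an edge of type $j$ we have $\del_x=\del_y+\del_j$, where $\del_j=\omega_j\cdot\nabla_\xi$.

Give $F$ and $\varphi$ weight $0$. Let each derivative in $\xi$ add $1$ to the weight, and each derivative in $t$ add $2$. By \eqref{mcf}, $u_t$ has weight $1$. We construct $w_n,\psi_n$ of weight $n$. With $X_n=\del_yw_n+\del_jw_{n-1}$, the left side of \eqref{E} is
\[
\Theta+\operatorname{Im}\frac{X_1}{X_0}+\operatorname{Im}\Big(\frac{X_2}{X_0}-\frac{X_1^2}{2X_0^2}\Big)+\text{terms of weight at least }3 .
\]
At weight $0$, \eqref{C} and \eqref{E} hold by the definition of $w_0$ and $\psi_0$. At weights $n=1,2$ they form the system of Lemma~\ref{cell} for $(w_n,\psi_n)$, with right sides $P_n,Q_n$ determined by the earlier terms. We only have to arrange that $\int Q_n\,ds=0$.

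\emph{Weight $1$.} Here $Q_1=-\operatorname{Im}(\del_jw_0/X_0)-u_t\times w_0$. This is affine on each edge and zero at the midpoint, so its integral vanishes. Let $(w_1^\circ,\psi_1^\circ)$ be the solution for $\varphi=0$. Regard $\varphi$ as a function of $z=u(\xi,t)$, and let $Z=i\nabla_z\varphi$. Then $F\omega_j\times Z=\del_j\varphi$, so for general $\varphi$ a solution is
\[
w_1=w_1^\circ+Z,\qquad\psi_1=\psi_1^\circ+\tfrac12w_0\times Z .
\]
Note that $X_1$ does not depend on $\varphi$.

\emph{Weight $2$.} The part of $Q_2$ which involves $\varphi$ is
\[
\del_t\varphi|_\xi-u_t\times Z-\operatorname{Im}(\del_jZ/X_0).
\]
The first two terms combine to $\del_t\varphi|_z$. For the third, since $FR_{-\Theta}=N^{-1}$,
\[
\int\operatorname{Im}(\del_jZ/X_0)\,ds=\ell_*\sum_jD^2\varphi(\tau_j,F\omega_j)=\tfrac32\ell_*\,N^{-1}:D^2\varphi .
\]
The total length is $\int ds=\frac32\ell_*\tr N^{-1}$. So the solvability condition is
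\[
\varphi_t-\mathfrak a:D^2\varphi=\mathfrak g,
\]
where $\mathfrak a$ is the uniformly elliptic matrix in \eqref{Theta}, and $\mathfrak g$ has weight $2$ and depends only on $u$. Solve this equation on $\TT$ with $\varphi(0)=0$.

\emph{Estimates.} By \eqref{lam}, $|\mathfrak g|\le C\lambda^2$. The maximum principle gives $|\varphi|\le C\log(2+t/R^2)$. After rescaling parabolic cylinders of size $c/\lambda$ to unit size, $\mathfrak a$ and $\lambda^{-2}\mathfrak g$ have bounded derivatives. Schauder estimates, which hold up to $t=0$, now bound each derivative of $\varphi$ of weight $n$ by $C\lambda^n\log(2+t/R^2)$. Thus every term of weight $n\ge1$ is $O(\widetilde\lambda^n)$, where
\[
\widetilde\lambda=\lambda\log(2+t/R^2)\le C/R,\qquad\int_0^\infty\widetilde\lambda^3\,dt\le C/R .
\]
In particular, \eqref{C} and \eqref{E} hold with errors $O(\widetilde\lambda^3)$. The time derivative of the error in \eqref{C} is also $O(\widetilde\lambda^3)$.

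\emph{Making \eqref{C} exact.} Let $\tau_e(t)$ be the value of $\tau_j$ at the midpoint of the edge $e$. Let $\mathsf b\ge0$ be a fixed bump function supported in the interior of an edge. Adding $c_e(t)\,\mathsf b\,i\tau_e$ to $w$ changes the integral over $e$ of the right side of \eqref{C} by exactly
\[
c_e\int_e\mathsf b\,(u_x+w_x)\cdot\tau_e\,dx .
\]
The last integral is bounded below. So we can choose $c_e$ to make \eqref{C} hold after integration over $e$, and then $c_e,c_e'=O(\widetilde\lambda^3)$. Keep the values of $\psi$ at the vertices, and redefine it on the edges by integrating \eqref{C}. This changes $\psi$ and $\psi_t$ by $O(\widetilde\lambda^3)$.

Now put $\hg=u+w$, and let $\widehat h$ be the right side of \eqref{E}. It is a Hamiltonian for $\hg$, and $|\widehat h-\widehat\theta|\le C\widetilde\lambda^3$. This proves iii), and i) and ii) follow from the construction.
\end{proof}

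\section{Stability}

Let $u$ and $\hg$ be as in Proposition~\ref{approx}, and let $\gamma(t)$ be a honeycomb moving by curvature. Write $\Theta_e(t)$ for the value of $\Theta$ at the midpoint of the edge $e$, and set
\[
\rho(t)=\max_{\text{vertices}}|\gamma-\hg|+\max_e\,\sup_e|\theta-\Theta_e| .
\]

\begin{proposition}\label{stable}
For each small $\eta>0$ there is $\sigma>0$, depending only on $\eta$, $\calK$ and the constant in \eqref{lam}, with the following property. Suppose that $1/R\le\sigma$ and $\rho(0)\le\sigma$. Suppose also that at $t=0$ the form $\alpha(\hg,\gamma)$ has a periodic primitive $\chi$ with $|\chi|\le\sigma$ at the vertices. Then the flow is a honeycomb on all of $[0,T)$, and $\rho\le\eta$ there.
\end{proposition}

\begin{proof}
Take $\sigma<\eta/2$, and work on an initial time interval on which $\rho\le\eta$. We shall show that $\rho\le\eta/2$ on it.

\emph{Step 1: geometry.} The arcs $\gamma(e)$ and $\hg(e)$ are graphs of slope $O(\eta)$ over the direction $\tau_e$, with lengths between $c$ and $C$. On each region of fixed size, $\gamma$ is $O(\eta)$-close to an affine honeycomb. Also $|\gamma-u|\le C$, and $u$ is uniformly bi-Lipschitz. So $\gamma$ stays embedded, and non-adjacent edges are a definite distance apart.

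The Gaussian density ratios of the standard triod are at most $3/2$. For small $\eta$, those of $\gamma$ are therefore at most $1.51$ below a fixed scale, and \eqref{reg} applies. In particular, the flow cannot become singular while $\rho\le\eta$.

\emph{Step 2: the action.} For each edge $e$, consider on the set of $(x,x',t)$ with $x,x'\in e$ the form
\[
\alpha\big(\hg(x',t),\gamma(x,t)\big)+\big(\theta(x,t)-\widehat h(x',t)\big)\,dt .
\]
It is closed by \eqref{alpha}, since $\theta$ and $\widehat h$ are Hamiltonians. At a vertex $o$, the forms of the three edges agree on the line $x=x'=o$. The union of these sets retracts onto the diagonal at $t=0$, where the form is $d\chi$. So it has a periodic primitive $\calA(x,x',t)$ extending $\chi$. At a point where $\gamma(x)=\hg(x')$,
\begin{equation}\label{crit}
\del_x\calA=\del_{x'}\calA=0,\qquad\del_t\calA=\theta(x)-\widehat h(x').
\end{equation}

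Let $S_e(t)$ be the set of $(x,x')\in e\times e$ with $(\gamma(x)-\hg(x'))\cdot\tau_e=0$. This is an arc, parametrized by the common coordinate $r$ along $\tau_e$, and it depends on $t>0$ in a locally Lipschitz way. On it $\gamma-\hg=f(r)\,i\tau_e$, where $f$ is the difference of the two graph functions, and
\[
d\calA=f\,dr,\qquad|f'|\le C\eta .
\]
Let $\calA_+(t)$ be the maximum of $\calA$ over all the $S_e(t)$.

\emph{Step 3: at a maximum point, $f=0$ and $f'\le0$.} This is clear in the interior of an arc. Suppose the maximum is at the end of an arc near the vertex $o$, and let $\mathbf d=\gamma(o)-\hg(o)$. If $\mathbf d=0$, then this end is $(o,o)$ and $f=0$ there, so maximality gives $f'\le0$.

Suppose that $\mathbf d\ne0$. The ends of all three arcs near $o$ are within $C|\mathbf d|$ of $(o,o)$. At each of them, therefore,
\begin{equation}\label{ends}
|\calA-\calA(o,o,t)|\le C_1|\mathbf d|^2,
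\end{equation}
with $C_1$ independent of $\eta$. Reverse the three vectors $\tau_e$ if necessary, so that they point away from $o$. This changes the signs of both $r$ and $f$, and so preserves $f\,dr$ and $f'$. The three vectors make angles close to $2\pi/3$, so one of them has $\mathbf d\cdot i\tau_e\ge|\mathbf d|/3$. At the end of the corresponding arc,
\begin{equation}\label{fd}
f\ge|\mathbf d|/4 .
\end{equation}
If $\eta$ is small, this arc is longer than $20C_1|\mathbf d|$, and $f\ge|\mathbf d|/8$ along an initial piece of that length. Along this piece $\calA$ increases by more than $2C_1|\mathbf d|^2$. By \eqref{ends}, this contradicts maximality.

\emph{Step 4: the action stays small.} At a maximum point, the two curves intersect and $\theta\le\widehat\theta$. Compare with a point of $S_e(t-h)$ at distance $O(h)$, and use \eqref{crit}. This gives
\[
\limsup_{h\downarrow0}\frac{\calA_+(t)-\calA_+(t-h)}h\le\sup|\widehat\theta-\widehat h| .
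\]
The function $\calA_+$ is continuous, and the same argument applies to the minimum. At $t=0$ we have $|\calA|\le C\sigma$ on the arcs. By Proposition~\ref{approx} iii), it follows that
\begin{equation}\label{action}
|\calA|\le C\sigma\quad\text{on every }S_e(t).
\end{equation}

\emph{Step 5: conclusion.} First let $t\le t_0\le1$. By \eqref{reg}, the vertices have moved by at most $C\sqrt{t_0}$. Fix a point $z_0$ of the initial network, lifted to the plane, and let $\theta_0$ be the angle there. The inequality
\[
|\theta-\theta_0|\le C\sigma\,(1+|z-z_0|^2+2t)
\]
holds at $t=0$. Its right side solves the heat equation on the network by \eqref{heat}, so it persists. Thus $\rho\le C(\sigma+\sqrt{t_0})$, and we fix $t_0$ with $C\sqrt{t_0}\le\eta/4$.

For $t\ge t_0$, \eqref{reg} gives $|f''|\le C(t_0)$. Since $f$ has a primitive bounded by \eqref{action}, interpolation gives $|f|+|f'|\le C(t_0)\sigma^{1/3}$. By \eqref{fd}, the same bound holds for $\mathbf d$ at every vertex. The part of $\gamma(e)$ not covered by $S_e$ has length $O(|\mathbf d|)$ and bounded curvature. Hence $\rho\le C(t_0)\sigma^{1/3}$.

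For small $\sigma$ we get $\rho\le\eta/2$ in both ranges. With Step 1, the proposition follows by continuity.
\end{proof}

\section{Long-time existence}

To prove Theorem~\ref{thmB}, we must construct a solution $u$ from information about single grains. Parametrize all edges with constant speed, and let $\calK$ be a compact set of admissible matrices of determinant one.

\begin{definition}
A honeycomb is \emph{$\eta$-almost affine} if for each $p\in\Lambda$ there is an affine map $A_p$, with linear part $F_p\in\calK$, such that $\gamma$ is $\eta$-close to $A_p+w_0(F_p,\cdot)$ in $C^1$ on the edges in $B_{10}(p)$.
\end{definition}

We always choose the $A_p$ equivariantly. The first lemma rests on a Liouville theorem of Jin, Li, Tran and Tu \cite{JLTT}, which extends one of Caffarelli and Li \cite{CL}. It states that an entire convex function whose Monge--Amp\`ere measure is nonzero and periodic under a lattice is the sum of a quadratic polynomial and a function periodic under that lattice.

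\begin{lemma}\label{liouville}
Let $L_0<L_*$ and $\calK=\{F:\det F=1,\ 6\ell_*|a|\le L_0\}$. For every $\eta>0$ there is $\delta>0$ such that every honeycomb as in Theorem~\ref{thmB} is $\eta$-almost affine.
\end{lemma}

\begin{proof}
The set $\calK$ is admissible by \eqref{threshold}. Suppose the conclusion fails at $p=0$ for a sequence with $\delta\to0$. After rigid motions, a subsequence converges in $C^1$ on each edge to a map $\gamma:H\to\CC$. Its edges of type $j$ are segments in the direction $\omega_j$, possibly of length zero. Its cells are convex polygons of area $1$ and perimeter at most $L_0$.

Consider the triangulation with vertex set $\Lambda$ which is dual to $H$. Define a vector field equal to $\gamma(o)$ on the triangle containing the vertex $o$. Across each side it jumps by a nonnegative multiple of the normal in the direction of crossing. It is therefore the gradient of a convex piecewise affine function $\Phi$; this is Maxwell's classical lifting. The subdifferential of $\Phi$ at $p\in\Lambda$ is the corresponding cell of $\gamma$. So the Monge--Amp\`ere measure of $\Phi$ consists of a unit mass at each point of $\Lambda$.

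By the Liouville theorem, $\gamma(\xi+p)=\gamma(\xi)+Fp$ for all $p\in\Lambda$, where $F$ is symmetric and positive with $\det F=1$. By \eqref{close}, the edge lengths are the $\ell_j(F)$. Hence $F\in\calK$ and $\gamma$ is a translate of $\gamma_F$, a contradiction.
\end{proof}

\begin{lemma}\label{glue}
Let $\gamma$ be an $\eta$-almost affine honeycomb with grains of area one, with $\eta$ small. There is an equivariant area-preserving diffeomorphism $u_0$ such that $\|u_0-A_p\|_{C^{n_0}(B_2(p))}\le C\eta$ for all $p$, and such that $\alpha(u_0,\gamma)$ has a periodic primitive on $H$ equal to $\psi_0(Du_0,\xi)+O(\eta)$.
\end{lemma}

\begin{proof}
Let $\phi_p=\phi(\cdot-p)$ be a smooth partition of unity with $\phi$ supported in $B_2(0)$, and put $\widetilde u=\sum\phi_pA_p$. Neighboring maps $A_p$ are $O(\eta)$-close, so $\widetilde u=A_p+O(\eta)$ near $p$, with all derivatives. Thus $\widetilde u$ is an equivariant local diffeomorphism, hence a diffeomorphism, and $f=\det D\widetilde u-1=O(\eta)$. On $H$, the form
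\[
\mathfrak e=\alpha(\widetilde u,\gamma)-d\big[\psi_0(D\widetilde u,\xi)\big]
\]
is $O(\eta)$. Since the grains have area one, its integral around any cell equals the integral of $f$ over that cell.

We claim that there is a periodic $1$-form $\vartheta$ on the plane, of size $O(\eta)$ with all derivatives, such that
\[
d\vartheta=f\,\Omega,\qquad\int_e\vartheta=\int_e\mathfrak e\quad\text{for every edge }e .
\]
Let $\Omega_p$ be the translates of a $2$-form of integral one supported inside a cell. By the Poincar\'e lemma with compact supports, $\phi_pf\,\Omega=d\vartheta_p+c_p\Omega_p$, with $\vartheta_p=O(\eta)$ supported in $B_3(p)$. For the edge $e$ between the cells $p$ and $q$, fix a form $\vartheta_e$ supported in the interior of their union, with $d\vartheta_e=\Omega_p-\Omega_q$. Its integral is $\pm1$ over $e$ and $0$ over the other edges. Adding multiples of size $O(\eta)$ of the $\vartheta_e$ to $\sum\vartheta_p$, we obtain a form $\vartheta$ with the required edge integrals. Then $d\vartheta-f\,\Omega$ is a combination of the $\Omega_p$ whose integral over each cell is zero, so it vanishes. All these choices can be made periodically.

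Now apply Moser's method \cite{Mo}. Define $Y_s$ by $\iota_{Y_s}(\Omega+s\,d\vartheta)=-\vartheta$. Let $\Psi_s$ be its flow, and put $U=\widetilde u\circ\Psi_s$. Then $u_0=U|_{s=1}$ preserves area, and $u_0-\widetilde u=O(\eta)$ with all derivatives. Since $\widetilde u^*\Omega=\Omega+d\vartheta$ and $\vartheta(Y_s)=0$,
\[
\del_sU\times dU=\Psi_s^*\big(-\vartheta+(1-s)\,\iota_{Y_s}d\vartheta\big)=\del_s\big[(1-s)\Psi_s^*\vartheta\big],
\]
where $d$ is the differential in $\xi$. Integrate the first identity in \eqref{alpha} for the pair $(\widetilde u,U)$ over $0\le s\le1$. This gives
\[
\alpha(\widetilde u,u_0)=\vartheta+d\int_0^1\tfrac12\,\del_sU\times(U-\widetilde u)\,ds .
\]
By the second identity in \eqref{alpha}, $\alpha(u_0,\gamma)-d[\psi_0(D\widetilde u,\xi)]$ is the sum of $\mathfrak e-\vartheta$ and the differential of a periodic function of size $O(\eta)$. Finally, $\mathfrak e-\vartheta$ has a primitive which vanishes at all vertices.
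\end{proof}

\begin{proposition}\label{shadow}
Let $\calK'$ be a compact set of admissible matrices, and let $\eta'>0$. The following holds for small $\eta$. Let $\gamma$ and $u_0$ be as in Lemma~\ref{glue}, and let $u$ solve \eqref{limit} with $u(0)=u_0$. As long as $Du\in\calK'$, the flow of $\gamma$ is a honeycomb. Moreover, its vertices, angles and edge lengths are within $\eta'$ of $u+w_0(Du,\cdot)$, $\Theta$ and $\ell_j(Du)$.
\end{proposition}

\begin{proof}
Set $R=\eta^{-1/n_0}$. Then $|D^nu_0|\le C\eta\le CR^{1-n}$ for $2\le n\le n_0$, so \eqref{lam} holds. Let $\hg$ be given by Proposition~\ref{approx}. By part i) of that proposition, $\rho(0)\le C/R$. By part ii), Lemma~\ref{glue} and \eqref{alpha}, the form $\alpha(\hg,\gamma)$ has a periodic primitive of size $O(1/R)$ at $t=0$. Now apply Proposition~\ref{stable}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thmB}]
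Choose $L'$ with $L_0<L'<L_1$, and let
\[
\calK'=\{F:\det F=1,\ 6\ell_*|a|\le L'\}.
\]
This set is admissible by \eqref{threshold}. For small $\delta$, Lemmas~\ref{liouville} and~\ref{glue} give $u_0$ with $Du_0\in\calK'$. By \eqref{wang}, $Du$ stays in $\calK'$ for all time. Proposition~\ref{shadow} then gives long-time existence, the bounds on edges and perimeters, and the bound on the distance to $u$.

It remains to prove convergence, and here constants may depend on the torus. Let $\mathcal V(t)=\min_{c\in\RR}\int(\theta-c)^2ds$. By \eqref{heat}, $\mathcal V'\le-2\int k^2ds$. By the Poincar\'e inequality on a connected graph, $\mathcal V\le C\int k^2ds$. So $\mathcal V$ decays exponentially, and $\int_0^\infty\!\int|k|\,ds\,dt<\infty$. Each grain therefore converges in $L^1$. The curvature is bounded and the edges are longer than $c$, so the network converges in $C^1$. The limit is a honeycomb with constant $\theta$, which is stationary.
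\end{proof}

\section{Singularities}

\subsection{The first singular time}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We first construct a family $\Gamma_0^\eps$. Dilate by $1/\eps$, and apply Proposition~\ref{approx} with $R=1/\eps$ on a short time interval. Keep the vertices of $\hg(0)$. Replace each edge by the graph over its chord of a polynomial of degree four, chosen so that $\theta=\Theta$ at both ends and $\int_e\alpha(\hg,\gamma)=0$. This gives a honeycomb with curvature $O(\eps)$. Its grains have area one, by Proposition~\ref{approx} ii). After scaling back, these honeycombs converge strongly to $u(0)$.

Now take any family as in the theorem. Corollary~\ref{sing} gives $\limsup T_\eps\le T_+$.

After dilation by $1/\eps$, the honeycomb $\Gamma_0^\eps$ is $\eta_\eps$-almost affine, with $F_p=Du(\eps p,0)$ and $\eta_\eps\to0$. Let $u^\eps$ be the solution in Proposition~\ref{shadow}, scaled back. Then $u^\eps(0)\to u(0)$ in $C^1$. For $T<T_-$, Corollary~\ref{C1} shows that $u^\eps\to u$ in $C^1$ uniformly on $[0,T]$. In particular, $Du^\eps$ lies in a fixed compact admissible set on this interval. Proposition~\ref{shadow} gives $T_\eps\ge T$ for small $\eps$, together with the strong convergence.
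\end{proof}

\subsection{Sharpness of the threshold}

We now prove the last assertion of Theorem~\ref{thmB}. It suffices to find area-preserving solutions with $\ell(0)>0$ and $T_+<\infty$, for which $6\ell_*|a|$ is uniformly as close to $L_*$ as we please at $t=0$. For small $\eps$, the dilated honeycombs constructed above then satisfy the three conditions of Theorem~\ref{thmB}, and they become singular by Theorem~\ref{thmC}.

In this subsection write $\xi=x+iy$. If $\det Du=1$, then \eqref{ell} gives
\[
\mathfrak l:=4|a|\,\ell_0(Du)/\ell_*=3|u_x|^2-|u_y|^2+2 .
\]
Let $F_r=\operatorname{diag}(r^{-1/2},r^{1/2})$. At $r=3$ we have $\ell_0=0$, $\ell_1=\ell_2>0$ and $6\ell_*|a|=L_*$; this is the tiling by rhombi.

Put $q(x)=2\sin x+\sin3x=(1+4\cos^2x)\sin x$. Let $(P,Q)$ be a periodic divergence-free vector field with $8Q_y=q(x)\cos\sqrt3y$. Define $u(0)$ by applying first the flow of this field for time $s^2$, then the shear $(x,y)\mapsto(x,y+s\sin x)$, and then $F_r$ with $r=3-\kappa s^2$. This map preserves area. Its periods $2\pi$ and $2\pi i/\sqrt3$ lie in $\eps\Lambda$ when $\eps=2\pi/(3n\ell_*)$, $n\in\mathbb N$.

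For bounded $\kappa$, using \eqref{mcf}, we have at $t=0$
\begin{align*}
u&=F_r\big(x+s^2P,\ y+s\sin x+s^2Q\big)+O(s^3),\\
u_t&=F_r\big(s^2\mathcal LP,\ -\tfrac34s\sin x+s^2\mathcal LQ\big)+O(s^3),
\end{align*}
where $\mathcal L=\frac34\del_x^2+\frac14\del_y^2$. The error terms are $O(s^3)$ with all derivatives. Therefore
\begin{align*}
s^{-2}\,\mathfrak l&=\tfrac43\kappa+9\cos^2x-q(x)\cos\sqrt3y+O(s),\\
s^{-2}\,\del_t\mathfrak l&=-\tfrac{27}2\cos^2x-\mathcal L\big(q(x)\cos\sqrt3y\big)+O(s).
\end{align*}
The function $9\cos^2x-q(x)\cos\sqrt3y$ is at least $5\cos^2x-1$. Its minimum $-1$ is attained exactly where $\sin x\cos\sqrt3y=1$. At these points $q''=7q$, so the second expression equals $-\frac{21}4+\frac34+O(s)<0$.

Fix a small $s$. The function $\mathfrak l$ increases strictly with $\kappa$, and its minimum is $0$ for some $\kappa=\frac34+O(s)$. For this value, $\del_t\mathfrak l<0$ at the minimum points, so $\ell(t_1)<0$ for some $t_1>0$. Now increase $\kappa$ slightly. Then $\ell(0)>0$, and $\ell(t_1)$ is still negative by Corollary~\ref{C1}. Finally, $Du(0)\to F_3$ uniformly as $s\to0$. This completes the proof of Theorem~\ref{thmB}.\qed

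\section{Final comments and further directions}

\subsection{A level set interpretation}

In terms of $v=u^{-1}$, equation \eqref{limit} reads
\[
v_t+J\nabla\Theta\cdot\nabla v=0,\qquad\Theta=-\arg\frac{\del v}{\del z}.
\]
For real-valued $v$, this is the level set equation of the curve-shortening flow. By \eqref{DV} and \eqref{labels}, the label map of a moving honeycomb is formally a lattice-valued solution. So one equation describes curves, networks and Lagrangian graphs. We have not developed a weak theory for it which includes all three.

\subsection{Unequal areas}

Theorem~\ref{thmA} allows arbitrary areas, but Theorems~\ref{thmB} and~\ref{thmC} do not. Equal areas enter through \eqref{wang} and Lemma~\ref{liouville}. In general, \eqref{limit} preserves $\det Du$ as a function of $\xi$, and its stationary solutions are rotated gradients of convex functions, that is, rotated optimal transport maps. It would be interesting to know which distributions of areas admit a version of Theorem~\ref{thmB}.

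\subsection{Past the first singular time}

Our results stop at the first singular time. If an edge collapses there with bounded curvature, the flow can be restarted by \cite{INS,LMPS}. The standard transition produces two five-sided and two seven-sided grains, and after it neither the angle nor the label map is single-valued. We do not know the macroscopic law in the presence of such defects. In particular, the conjectures of \cite{Sch} on the coarsening of disordered networks are not addressed here.

\end{document}
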